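\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,titlesec}
\usepackage[margin=2.2cm]{geometry}
\setlist[enumerate]{topsep=0pt,noitemsep,label=\textup{(\roman*)}}
\swapnumbers
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\numberwithin{equation}{subsection}
\titleformat{\section}[block]{\filcenter\normalfont\large\bfseries}{\thesection.}{1em}{}
\titleformat{\subsection}[runin]{\normalfont\itshape}{\textup{\bfseries\thesubsection.}}{.5em}{}
\titleformat{\subsubsection}[runin]{\normalfont\itshape}{\textup{\bfseries\thesubsubsection.}}{.5em}{}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}\newcommand{\kbar}{\bar k}
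\newcommand{\MT}{G_{\mathrm{MT}}}
\newcommand{\cA}{\mathscr A}\newcommand{\cG}{\mathscr G}\newcommand{\cL}{\mathscr L}
\newcommand{\cM}{\mathscr M}\newcommand{\cN}{\mathscr N}\newcommand{\cO}{\mathscr O}
\newcommand{\cP}{\mathscr P}\newcommand{\cV}{\mathscr V}\newcommand{\cY}{\mathscr Y}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nm}{Nm}\DeclareMathOperator{\Nrd}{Nrd}\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Image}{Im}

\begin{document}

\begin{center}
\textbf{\Large The Mumford--Tate conjecture for $\ell$-adic monodromy of type B}
\bigskip

{\large (with an application to images of Galois representations)}
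\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{.6cm}

{\small
\begin{quote}
\textbf{Abstract.} Let $A$ be an abelian variety over a finitely generated field of characteristic~$0$. We prove that every simple factor of type $\mathrm B_m$ ($m\geq 1$) of the $\ell$-adic monodromy group of $A$ is a factor of its Mumford--Tate group. Hence the Mumford--Tate conjecture holds whenever all simple factors of the $\ell$-adic group are of this type. Nothing is assumed about the Mumford--Tate group, the endomorphisms or the reduction of~$A$. For abelian varieties with endomorphism ring $\Z$, this settles the case of smallest possible rank, as well as infinitely many dimensions left open by Pink. The proof is a $p$-adic transcendence argument on a Hecke orbit of Kuga--Satake type.
\end{quote}}

\section*{Introduction}

\noindent
Let $A$ be an abelian variety over a finitely generated field $k\subset\C$. Put $V=\mathrm H_1(A(\C),\Q)$ and let $\MT\subset\GL(V)$ be the Mumford--Tate group. For a prime number $\ell$, let $\rho_\ell$ be the Galois representation on $V\otimes\Q_\ell$, and let $G_\ell$ be the identity component of the Zariski closure of its image. By \cite{DelHodge} we have $G_\ell\subset\MT\otimes\Q_\ell$, and the Mumford--Tate conjecture asserts that this is an equality. Cadoret and Moonen \cite{CMnote} have shown that $\Image(\rho_\ell)$ has bounded index in the $\Z_\ell$-points of its Zariski closure. So the conjecture is what is still needed to describe these images up to bounded index.

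The known cases rest on restrictions that $G_\ell$ must satisfy. It is reductive, it has the same commutant and the same connected centre as $\MT$, and its weights are minuscule; see \cite{Faltings}, \cite{Pink} and \cite{Vasiu}, and \cite{Commelin} for products. These restrictions cannot exclude a proper subgroup of $\MT$ that looks like the Mumford--Tate group of some other abelian variety. The first example is Mumford's $\SL_2^3\to\Sp_8$, studied in \cite{MZ} and \cite{Noot}. (The Tate conjecture for fourfolds, for which see \cite{BroeJiang}, is proved without deciding this case.) Further examples are $\Sp_4^3\to\Sp_{64}$ and $\Spin_{13}\to\Sp_{64}$.

Our main result excludes all such subgroups of odd orthogonal type. We say that a simple group is \emph{of type} B if its root system is $\mathrm B_m$ for some $m\geq1$; this includes $\mathrm A_1=\mathrm B_1$ and $\mathrm C_2=\mathrm B_2$.
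\medskip

\noindent\textbf{Theorem A.} \emph{Every simple factor of type \textup{B} of $G_\ell\otimes\Ql$ is a simple factor of $\MT\otimes\Ql$.}
\medskip

\noindent
Vasiu \cite{Vasiu} has proved the conjecture when $\MT$ is of type B. In Theorem~A the hypothesis concerns only $G_\ell$, and $\MT$ could a priori be a full group of symplectic similitudes. Together with \cite{CMadelic} we obtain the following.
\medskip

\noindent\textbf{Theorem B.} \emph{Suppose that, for one prime number $\ell$, all simple factors of $G_\ell\otimes\Ql$ are of type~\textup{B}. Then $G_\ell=\MT\otimes\Q_\ell$ for every $\ell$. After a finite extension of $k$, the index $[\MT(\Z_\ell):\Image(\rho_\ell)]$ is bounded as $\ell$ varies, and $\Image(\rho_\ell)$ contains the homotheties $\Z_\ell^\times$ for almost all~$\ell$.}
\medskip

\noindent
If $\End(A_{\kbar})=\Z$, the rank of $G_\ell$ is at least $\log_2(\dim A)+2$; see \cite{Orr}. Pink (\cite{Pink}, Theorem~5.14) proves the conjecture for such $A$ unless $2\dim A$ is a $j$-th power or equals $\binom{2j}{j}$ for some odd $j>1$.
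\medskip

\noindent\textbf{Corollary C.} \emph{Suppose $\End(A_{\kbar})=\Z$. The Mumford--Tate conjecture holds for $A$ in the following cases:}
\begin{enumerate}
\item \emph{$G_\ell$ has rank $\log_2(\dim A)+2$;}
\item \emph{$2\dim A=4^t$ for an odd prime $t$, or $2\dim A=2^t$ for a prime $t\equiv3\bmod 4$.}
\end{enumerate}
\medskip

\noindent
The dimensions in (ii) are $4,32,64,512,1024,\ldots$, and none of them is covered by Pink's theorem. We do not prove the full conjecture: our method says nothing about factors of other types (see Remark~\ref{rem:limits}).
\medskip

Here is the idea of the proof. A factor of type B gives a Galois-stable quadratic space $E$ of odd dimension inside $\End(V\otimes\Ql)$. We add $n$ trivial dimensions to $E$. The resulting spin group acts on the Tate module of an abelian variety $\cA$ built from copies of $A$, and we study the orbit of $\cA$ under this group in the Siegel modular variety (Section~\ref{sec:orbit}). Because $\dim E$ is odd, Frobenius fixes a vector of $E$, and this vector is an endomorphism of the reduction of $A$. It forces many points of the orbit to be congruent modulo $p$ (Section~\ref{sec:spheres}). An auxiliary polynomial then shows that the Zariski closure of the orbit has dimension $O(n)$ (Section~\ref{sec:upper}). For large $n$, such a small closure is possible only if the Mumford--Tate group respects $E$ (Section~\ref{sec:end}).

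Several ingredients have precedents. The extra Tate class in odd rank is familiar from K3 surfaces; see \cite{Charles1}. Enlarging a quadratic space by a definite summand is a device used in \cite{MP} and \cite{Charles2}. The action of automorphisms of a special fibre on its deformations is central to Chai's work on Hecke orbits \cite{Chai}. The extrapolation follows Schneider's method in its $p$-adic form, as in \cite{SerreExp}; transcendence methods were applied to the isogeny theorem in \cite{Chud} and \cite{Bost}.

\subsection*{Notation and conventions.}
A simple factor of a reductive group is an almost simple normal subgroup over an algebraic closure. We fix $\overline\Q\subset\Ql$. For a quadratic form $q$ we write $(\ ,\ )$ for the bilinear form with $(x,x)=q(x)$, and $L^\vee$ for the dual of a lattice $L$. A lattice is integral if $L\subset L^\vee$. Heights are absolute logarithmic heights.

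\section{A Hecke orbit of Kuga--Satake type}\label{sec:orbit}

\subsection{Reduction to number fields.}\label{ssec:red}
Spread $A$ out to an abelian scheme over a smooth variety over $\Q$. By \cite{SerreRibet} there is a closed point at which $G_\ell$ is unchanged. The Mumford--Tate group of the fibre at this point contains $G_\ell$, hence the connected geometric monodromy group, and so it equals the generic Mumford--Tate group (see \cite{Andre}). We may therefore assume that $k$ is a number field. We freely replace $k$ by a finite extension. In particular, $\Image(\rho_\ell)\subset G_\ell(\Q_\ell)$ and all endomorphisms of $A$ are defined over $k$. Fix a polarization of $A$, with Riemann form $\psi$ and Rosati involution $\dagger$.

\subsection{The vector representation.}\label{ssec:vector}
Let $H$ be a simple factor of $G_\ell$ of type $\mathrm B_m$, and put $r=2m+1$. By \cite{Pink}, Corollary~5.11, every non-trivial irreducible $H$-submodule of $V\otimes\Ql$ has minuscule highest weight. It is therefore the spin representation $S$, and
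\[
V\otimes\Ql=(S\otimes V')\oplus V'',
\]
with $H$ acting trivially on $V'$ and $V''$. Let $\varepsilon$ be the projector onto $S\otimes V'$. The $H$-module $\End(S)$ is multiplicity free and contains the vector representation $\overline E$, of dimension $r$, acting by Clifford multiplication. We view $\overline E$ inside $\End(V\otimes\Ql)$, acting as zero on $V''$. Then $[\overline E,\overline E]=\Lie H$, and $G_\ell$ acts on $\overline E$ by conjugation, with image $\SO(\overline E)$.

The involution $\dagger$ preserves $\End(S)$, which is the algebra generated by $\Lie H$. So it acts on $\overline E$ by a sign $\tau$. Define a non-degenerate quadratic form $q$ on $\overline E$ by $w^\dagger w=q(w)\varepsilon$.

\begin{lemma}\label{lem:tate}
There exist a totally real number field $F\subset\Ql$, with induced place $\lambda$, and an odd prime $p\neq\ell$, with the following properties.
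\begin{enumerate}
\item We have $\varepsilon\in\End^0(A)\otimes F$, and $-1$ is a square in $F_\lambda$.
\item The space $\overline E$ comes from a Galois-stable subspace $E\subset\End(V\otimes F_\lambda)$ that has an orthonormal basis.
\item There are places $v_1,\ldots,v_r$ of $\kbar$ above $p$, of good reduction, and a basis $e_1,\ldots,e_r$ of $E$ with $q(e_i)=1$, such that $e_i\in\End^0(A_{v_i})\otimes F$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Chebotarev's theorem there is a place $v$ of $\kbar$ of good reduction, above an odd prime $p\ne\ell$, whose Frobenius $\pi$ has the largest number of distinct eigenvalues possible for an element of $G_\ell$. Then $\pi$ lies in a maximal torus $T$ and separates the weights of $T$ on $V$.

As $r$ is odd, $T$ fixes a line in $\overline E$. This line contains an element $e_0$ with $e_0^2=\varepsilon$. The weights of $S$ are non-zero and have multiplicity one, so $e_0$ acts on each weight space of $T$ by a scalar in $\{0,\pm1\}$. Thus $e_0\in\Q[\pi]\otimes\overline\Q$.

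Put $e=e_0$ if $\tau=1$ and $e=\sqrt{-1}\,e_0$ if $\tau=-1$, so that $q(e)=1$. View $e$ as a function on the eigenvalues $\alpha$ of $\pi$. Since $\dagger$ acts on $\Q[\pi]$ as complex conjugation, $e(\bar\alpha)=\tau e(\alpha)=\overline{e(\alpha)}$. Hence $e$ is fixed by every complex conjugation of $\overline\Q$, and $e\in\Q[\pi]\otimes F$ for a totally real field $F$. The element $\varepsilon=e^\dagger e$ lies in $\End^0(A_v)\otimes F$. By Faltings's theorem it also lies in $\End^0(A)\otimes F_\lambda$, hence in $\End^0(A)\otimes F$.

The Galois conjugates of $e$ span $\overline E$, because $\overline E$ is irreducible. Let $E$ be their $F_\lambda$-span and choose a basis $e_i$ among them. Each $e_i$ is an endomorphism of the reduction at a conjugate $v_i$ of $v$. Finally, we can enlarge $F$, keeping it totally real, so that $F_\lambda$ contains any given finite extension of $\Q_\ell$. This gives the remaining conditions.
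\end{proof}

\subsection{Lattices in $E$.}\label{ssec:lattices}
Let $O$ be the ring of integers of $F$, put $d=[F:\Q]$, and let $\varpi$ be a uniformizer of $O_\lambda$. Let $\Lambda_*\subset E$ be the lattice spanned by an orthonormal basis. Let $z_1,\ldots,z_r$ be the basis with $(z_j,e_i)=\delta_{ij}$. For $a\geq0$ and $0\leq i\leq r$ put
\[
\Lambda_{a,i}=\bigoplus_{j\leq i}\varpi^aO_\lambda z_j\ \oplus\ \bigoplus_{j>i}\varpi^{a+1}O_\lambda z_j ,\qquad\text{so that}\quad\Lambda_{a,0}=\Lambda_{a+1,r}.
\]
After enlarging $k$, all these lattices are Galois-stable. We write $Q=\Nm(\lambda)^{a/d}$.

We shall choose a large integer $n$ divisible by $4$, and then let $a$ tend to infinity. \emph{The constants $c_1,c_2,\ldots,\delta,\eta,\theta$, and the constants in exponents written as $O(\eta)$, depend only on the data chosen so far. The letter $C$ and the constants implied by $\ll$ may also depend on $n$, but not on $a$.}

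\subsection{An auxiliary abelian variety.}\label{ssec:aux}
Choose a space $U=\Q^{N}$ with its standard form, and pairwise anticommuting orthogonal matrices $\gamma_0,\ldots,\gamma_n$ on $U$, such that $\gamma_1,\ldots,\gamma_n$ are symmetric and $\gamma_0^{\mathrm t}=\tau\gamma_0$. (Suitable tensor products of $2\times2$ matrices will do.) Put
\[
W=\varepsilon(V\otimes F)\otimes_\Q U .
\]
This is a $\Q$-Hodge structure with an action of $F$, polarized by the trace to $\Q$ of the product of $\psi$ and the form on $U$. Choose a self-dual lattice $W_\Z\subset W$. It defines a principally polarized abelian variety $\cA$, isogenous to a factor of a power of $A$. We equip $\cA$ with a level structure, of level at least $3$ and prime to $p\ell$, and enlarge $k$ so that everything is defined over $k$.

Let $w\in E$ act on $W_\lambda=W\otimes_FF_\lambda$ as $w\otimes\gamma_0$. Identify $F^n$, with the form $\sum x_i^2$, with the span of $1\otimes\gamma_1,\ldots,1\otimes\gamma_n$. Every vector $u$ of the orthogonal sum
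\[
\cV=E\oplus F_\lambda^n
\]
then acts on $W_\lambda$ as a self-adjoint operator with square $q(u)$. So $\cG=\Spin(\cV)(F_\lambda)$ is a subgroup of $\Sp(W\otimes\Q_\ell)$, acting trivially at the other places above $\ell$. Consider the $F$-groups
\[
J=\Spin(F^n)\ \subset\ I_i=\Spin(Fe_i\oplus F^n).
\]
They are compact at all real places. The group $J(F)$ acts on $\cA$ by quasi-isogenies that preserve the polarization. By Lemma~\ref{lem:tate}(iii), so does $I_i(F)$ on the reduction of $\cA$ at $v_i$.

For $I\in\{J,I_1,\ldots,I_r\}$, choose a compact open subgroup $\prod_{\fq\neq\lambda}K_\fq$ of the finite ad\`elic points of $I$ away from $\lambda$ that preserves $W_\Z\otimes\widehat\Z$ and the level structure. We take $K_p=\prod_{\fq|p}K_\fq$ small enough for the proof of Lemma~\ref{lem:analytic}. Let $I^\circ$ be the group of $t\in I(F)$ that lie in $K_\fq$ for all $\fq\neq\lambda$.

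\subsection{The orbit.}\label{ssec:points}
Let $X$ be the moduli scheme of principally polarized abelian varieties with level structure on which $\cA$ lies. Embed $X$ in a projective space, over $\Z$ with the level inverted, using a very ample power of the Hodge bundle on the minimal compactification (\cite{FC}, Chapter~V).

For $g\in\cG$, let $y(g)\in X(\kbar)$ be the abelian variety, $\ell$-power isogenous to $\cA$, with Tate module $g(W_\Z\otimes\Z_\ell)$. An element $\sigma\in\Gal(\kbar/k)$ acts on $\cV$ through some $h_\sigma\in\SO(E)$, and it normalizes $\cG$. Writing $g^\sigma=\rho_\ell(\sigma)g\rho_\ell(\sigma)^{-1}$, we have
\[
\sigma\bigl(y(g)\bigr)=y(g^\sigma),\qquad y(jg)=y(g)\quad\text{for } j\in J^\circ .
\]
The lattice $\cL_0=\Lambda_*\oplus O_\lambda^n$ is self-dual and Galois-stable. For $\Lambda=\Lambda_{a,i}$ define
\[
\Sigma(\Lambda)=\{g\in\cG : g\cL_0\cap E=\Lambda\},\qquad Y(\Lambda)=y\bigl(\Sigma(\Lambda)\bigr).
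\]
The set $Y(\Lambda)$ is Galois-stable. We abbreviate $Y_a=Y(\Lambda_{a,r})$.

\begin{lemma}\label{lem:count}
Let $\Lambda=\Lambda_{a,i}$ with $a$ large. Every $J^\circ$-orbit in $\Sigma(\Lambda)$ contains an element $g$ with
\begin{equation}\label{eq:reduced}
[\cL_0:\cL_0\cap g\cL_0]\leq CQ^{2rd}.
\end{equation}
We have $\#Y(\Lambda)\ll Q^{c_1n}$, and the points of $Y(\Lambda)$ have height $\ll a$.
\end{lemma}

\begin{proof}
Put $\cL=g\cL_0$ and $L=\cL\cap F_\lambda^n$. Since $\cL$ is self-dual, $L^\vee/L\cong\Lambda^\vee/\Lambda$, and this group has order $\ll Q^{2rd}$. So $L$ has index $\ll Q^{rd}$ in a maximal integral lattice $\tilde L$. The maximal integral lattices form finitely many orbits under $J(F_\lambda)$. They also form finitely many orbits under $J^\circ$, which is cocompact in $J(F_\lambda)$. We may thus assume that $\tilde L$ belongs to a fixed finite set. As $\cL_0\cap\cL$ contains $\Lambda\oplus(L\cap O_\lambda^n)$, we get \eqref{eq:reduced}.

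The index of $\cL_0\cap\cL$ in $\cL$ is the same as in $\cL_0$. A $\Z_\ell$-lattice of rank $s$ has at most $B^{s+1}$ sublattices, and as many overlattices, of index at most $B$. Here $s\leq(n+r)d$, so there are $\ll Q^{c_1n}$ possibilities for $\cL$. Each of them gives boundedly many points $y(g)$.

Finally, \eqref{eq:reduced} bounds the matrix coefficients of $g^{\pm1}$ on $\cV$ by a power of $Q$, hence also those on $W_\lambda$. So $y(g)$ is isogenous to $\cA$ by an isogeny of degree at most $Q^C$, and its Faltings height is $\ll a$. The comparison of heights in \cite{Faltings} and \cite{FC}, Section~V.4, gives the last assertion.
\end{proof}

We call $g$ \emph{reduced} if it satisfies \eqref{eq:reduced}. If $g$ is reduced, then so is every $g^\sigma$.

\section{Rational points on spheres}\label{sec:spheres}

\subsection{Notation.}\label{ssec:sphnot}
Fix $i\in\{1,\ldots,r\}$ and write $e=e_i$, $z=z_i$, $I=I_i$ and $\cV_i=Fe\oplus F^n$. Let $E'$ be the orthogonal complement of $e$ in $E$. It is spanned by the $z_j$ with $j\neq i$, and it contains $w=z-e$. Put $\Lambda=\Lambda_{a,i-1}$ and $\Lambda^+=\Lambda_{a,i}$. With $\Lambda'=\Lambda\cap E'$ we have
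\[
\Lambda=\Lambda'\oplus\varpi^{a+1}O_\lambda z,\qquad\Lambda^+=\Lambda'\oplus\varpi^{a}O_\lambda z .
\]
Given $g\in\Sigma(\Lambda)$, our aim is to find many $t\in I^\circ$ with $tg\in\Sigma(\Lambda^+)$.

Let $\cN(g)\subset\cV_i$ be the $O$-lattice that equals $Oe\oplus O^n$ away from $\lambda$ and equals $g\cL_0\cap(\cV_i\otimes_F F_\lambda)$ at $\lambda$. It is integral. Put $L(g)=\cN(g)\cap F^n$, and note that $L(g^\sigma)=L(g)$. We measure lengths in $\cV_i\otimes_\Q\R$ by the form $\mathrm{Tr}_{F/\Q}\circ q$.

\begin{lemma}\label{lem:round}
There is a $\delta\in(0,1/4)$ with the following property. If $a$ is large and $g\in\Sigma(\Lambda)$, then the set of $\sigma\in\Gal(\kbar/k)$ for which $\lambda^{-a}\cN(g^\sigma)$ has covering radius at most $Q^{-\delta}$ has measure at least $1/2$.
\end{lemma}

\begin{proof}
We first note that there is a $\theta>0$ such that, for all $x\in E\setminus\{0\}$, $c\in F_\lambda$ and $\epsilon>0$,
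\begin{equation}\label{eq:sublevel}
\mathrm{meas}\bigl\{\sigma : |(h_\sigma x,e)-c|_\lambda\leq\epsilon\|x\|_\lambda\bigr\}\ll\epsilon^\theta .
\end{equation}
Indeed, the functions $h\mapsto(hx,e)-c$ form a finite-dimensional space of analytic functions on the compact $\ell$-adic Lie group $\{h_\sigma\}$. If $(x,c)\neq0$ the function does not vanish on any open set, because open subgroups are Zariski dense in $\SO(E)$. The Weierstrass preparation theorem gives a bound of the form \eqref{eq:sublevel} near each pair consisting of a point of the group and a function of norm one. Compactness makes the bound uniform. Enlarging $k$ changes only the implied constant, so $\theta$ does not depend on $n$.

By the transference inequality, it suffices to show that for most $\sigma$ the lattice $\lambda^a\cN(g^\sigma)^\vee$ has no non-zero vector of length at most $Q^{2\delta}$. Call such a vector short, and write it as $ce+y$ with $c\in F$ and $y\in F^n$. Put $\cL=g\cL_0$ and $L=L(g)$. At $\lambda$, the lattice $\cN(g^\sigma)^\vee$ is the orthogonal projection of $h_\sigma\cL$. Hence $y\in\lambda^aL^\vee$.

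For each $y\in\lambda^aL^\vee$ choose $x_y\in E$ with $x_y+y\in\varpi^a\cL$. This vector lies in $\varpi^a\Lambda^\vee\subset\varpi^{-C}\Lambda_*$ and is unique modulo $\varpi^a\Lambda$. We get
\begin{equation}\label{eq:congr}
c\equiv(h_\sigma x_y,e)\bmod\varpi^{2a-C},\qquad q(x_y)+q(y)\in\varpi^{2a}O_\lambda .
\end{equation}
In particular $c$ and $q(y)$ lie in the fractional ideal $\lambda^{-C}$.

If $y=0$ then $c\in\lambda^{2a-C}$, and the vector cannot be short. Suppose $y\neq0$. Then $q(y)$ is non-zero and has norm $\ll Q^{4\delta d}$, so its valuation at $\lambda$ is at most $4\delta a+C$. By \eqref{eq:congr} the same holds for $q(x_y)$, so $x_y\notin\varpi^{2\delta a+C}\Lambda_*$. By \eqref{eq:sublevel}, for given $(c,y)$ the first congruence in \eqref{eq:congr} holds on a set of $\sigma$ of measure $\ll Q^{-\theta}$.

It remains to count the pairs $(c,y)$. There are $\ll Q^{2\delta d}$ choices for $c$. Non-zero vectors of $\lambda^aL^\vee$ have length $\gg1$, and those of $\lambda^aL$ have length $\gg Q$. Suppose $\lambda^aL^\vee$ contains $s$ vectors of length at most $Q^{2\delta}$ that are independent over $\Z$. Their combinations with integer coefficients in $[0,Q^{1-2\delta}/C]$ are distinct modulo $\lambda^aL$. Since $[L^\vee:L]\ll Q^{2rd}$, this forces $s\leq4rd$. So there are $\ll Q^{8\delta rd}$ choices for $y$. It now suffices to take $\delta$ with $(8r+2)d\delta<\theta$.
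\end{proof}

We call $g$ \emph{round} if $\lambda^{-a}\cN(g)$ has covering radius at most $Q^{-\delta}$.

Let $D$ be the quaternion algebra $(-1,-1)$ over $F$, and let $O_D$ be a maximal order. The algebra $D$ splits at $\lambda$ and above $p$.

\begin{lemma}\label{lem:quat}
There is an integer $c_2$ with the following property. Let $R\in F$ be totally positive. For each finite place $\fq$ let $\beta_\fq\in D_\fq$ have reduced norm $R$, with $\beta_\fq\in O_{D,\fq}$ for almost all $\fq$. Then for every $j\geq1$ there is a $\beta\in D$ with $\Nrd\beta=R$ and
\[
\beta\in O_{D,\fq}\,\beta_\fq\ \ (\fq\neq\lambda),\qquad\beta\in(1+p^jO_{D,p})\beta_p,\qquad\beta\in\ell^{-c_2j}O_{D,\lambda}\,\beta_\lambda .
\]
\end{lemma}

\begin{proof}
By the Hasse--Schilling theorem $R$ is a reduced norm, so we may assume $R=1$. Let $\Gamma$ be the group of elements of norm $1$ in $O_D[1/\lambda]$. It is a finitely generated cocompact lattice in $\SL_2(F_\lambda)$. Strong approximation gives a $\beta$ that satisfies the first condition, and by cocompactness we may take $\beta\beta_\lambda^{-1}$ in a fixed compact set.

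The group $\Gamma$ surjects onto $\SL_2(O/p^j)$. It has property $(\tau)$ with respect to congruence subgroups (\cite{Clozel}, Theorem~3.1). So the Cayley graphs of these quotients, for a fixed finite set of generators of $\Gamma$, are expanders, and their diameter is $O(j)$. We obtain the second condition by multiplying $\beta$ on the left by a word of length $O(j)$. The third condition then holds as well.
\end{proof}

\subsection{A $p$-adic chart.}\label{ssec:chart}
Put $\kappa=nd$. Choose a $\Q_p$-basis $X_1,\ldots,X_\kappa$ of the subspace $e\cdot(F^n\otimes\Q_p)$ of $\Lie I\otimes\Q_p$, and put
\[
t(\zeta)=\exp\Bigl(\sum\zeta_\nu X_\nu\Bigr),\qquad u(\zeta)=t(\zeta)^{-1}e\qquad(\zeta\in\Z_p^\kappa).
\]
Here $I$ acts on $\cV_i$ through $\SO(\cV_i)$. We take the $X_\nu$ sufficiently small. Then $t(\zeta)\in K_p$, and $\zeta\mapsto u(\zeta)$ is a bi-Lipschitz map onto an open neighbourhood of $e$ in the unit sphere of $Oe\otimes\Z_p\oplus O^n\otimes\Z_p$.

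\begin{proposition}\label{prop:approx}
There is an $\eta>0$ such that the following holds if $n$ is large and $a$ is large in terms of $n$. Let $g\in\Sigma(\Lambda)$ be reduced and round. Then there are integers $b\geq2$ and $s$ with $p^s\geq Q^\eta$, and a point $\zeta_*\in p^2\Z_p^\kappa$, such that every residue class modulo $p^{b+s}$ in $\zeta_*+p^b\Z_p^\kappa$ contains a point $\zeta$ for which
\[
\text{there is a } t\in I^\circ\text{ with }\ t^{-1}e=u(\zeta)\ \text{ and }\ tg\in\Sigma(\Lambda^+).
\]
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:approx}.}
Write $\cL=g\cL_0$, $\cN=\cN(g)$ and $L=L(g)$. We construct the unit vector $t^{-1}e$. Roundness will allow us to meet the congruence conditions, and a quaternionic line will be used to correct the norm. The value of $\eta$ is chosen in \ref{sss:global}.

\subsubsection{A short quaternionic line.}
Identify $F^n$ with $D^{n/4}$, so that $q(\beta u)=\Nrd(\beta)q(u)$. As $g$ is reduced, the lattice $\{u: O_Du\subset L\}$, of rank $nd$, has covolume $\ll Q^{8rd^2}$. If $n$ is large in terms of $\eta$, Minkowski's theorem gives a vector $u_0\neq0$ of length at most $Q^\eta$ with $O_Du_0\subset L$.

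Let $\pr$ be the orthogonal projection onto $Du_0$. There is a positive integer $\nu\ll Q^{O(\eta)}$, divisible in $O$ by $q(u_0)$, such that, globally and at each place,
\begin{equation}\label{eq:proj}
(y,O_Du_0)\subset O\quad\Longrightarrow\quad\pr(y)\in\nu^{-1}O_Du_0 .
\end{equation}
We may take for $\nu$ a fixed multiple of $\Nm_{F/\Q}q(u_0)$. In particular $\pr(\cN)\subset\nu^{-1}\cN$.

\subsubsection{The condition at $\lambda$.}\label{sss:lambda}
The lattice $\Lambda'$ is primitive in the self-dual lattice $\cL$, and $(\varpi^aw,\Lambda')\subset\varpi^{2a-C}O_\lambda$. So there is an $f_0\in\varpi^{2a-C}\cL$ such that $f_0-\varpi^aw$ is orthogonal to $E'$. The space $F_\lambda^n$ is split, so it contains a totally isotropic subspace of dimension $n/2-4>r$ orthogonal to $Du_0$. In this subspace we can choose $f_1\in\cL$ with $f_1\notin\varpi\cL+\Lambda$. Put
\[
\xi=f_0+f_1-\varpi^aw .
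\]
Then $\xi$ is orthogonal to $E'$, so $\xi\in\cV_i\otimes_FF_\lambda$. Moreover
\begin{equation}\label{eq:xi}
\xi\in\varpi^{-C}\cN_\lambda,\qquad q(\xi)=q(f_0+f_1)-q(\varpi^aw)\in\varpi^{2a-C}O_\lambda,\qquad(\xi,O_Du_0)\subset\varpi^{2a-C}O_\lambda .
\end{equation}

We claim that if $t\in I(F)$ and $u=t^{-1}e$ satisfies
\begin{equation}\label{eq:atlambda}
\varpi^au\in\xi+\varpi\cN_\lambda ,
\end{equation}
then $tg\in\Sigma(\Lambda^+)$. Indeed, $f=\varpi^a(u+w)$ lies in $\cL$ and is congruent to $f_1$ modulo $\varpi\cL$. Hence $\Lambda'\oplus O_\lambda f$ is primitive in $\cL$. It spans $E'\oplus F_\lambda u=t^{-1}E$, so it equals $\cL\cap t^{-1}E$. Since $t$ fixes $E'$ pointwise and $tf=\varpi^az$, we get $t\cL\cap E=\Lambda^+$.

\subsubsection{The conditions at the other places.}
For almost all $\fq$, the group $K_\fq$ is transitive on the unit sphere of $\cN_\fq$, by the theorems of Lang and Hensel. At every $\fq\ne\lambda$ the orbit $K_\fq e$ is open in the sphere. So there is an integer $n_0$, independent of $a$ and $g$, such that for $\fq\nmid p\lambda$ all unit vectors in $e+n_0\cN_\fq$ lie in $K_\fq e$.

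At $p$, fix an integer $c$, independent of $a$ and $g$, so large that
\[
\bigl(1-p^{2c}q(u_0)\bigr)^{1/2}e+p^cu_0=u(\zeta_*)\qquad\text{for some }\zeta_*\in p^2\Z_p^\kappa .
\]
By \eqref{eq:proj} there is a $b\geq2$ with $p^b\ll\nu$ such that, for all $\zeta\in\zeta_*+p^b\Z_p^\kappa$,
\[
\pr\bigl(u(\zeta)\bigr)=\alpha u_0\qquad\text{with }\alpha\in p^c(1+pO_{D,p}).
\]
Fix such a $\zeta$. Choose $s$ with $Q^\eta\leq p^s<pQ^\eta$. Choose $j=b+s+C$ such that every unit vector in $u(\zeta)+p^j\cN_p$ has the form $u(\zeta')$ with $\zeta'\equiv\zeta\bmod p^{b+s}$. Then $p^j\ll Q^{O(\eta)}$.

\subsubsection{A global unit vector.}\label{sss:global}
Put $M=n_0^2\,\nu^2\,p^{j+2c}\,\ell^{2c_2j+C}$, with $C$ a sufficiently large integer. Then $M\ll Q^{O(\eta)}$. We choose $\eta$, independently of $n$, so that $M\leq Q^{\delta/2}$ for large $a$.

As $g$ is round, every coset of $M\lambda^{-a}\cN$ contains a vector of length at most $1/2$. So there is a $y\in\cV_i$ of length at most $1/2$ that is congruent, modulo this lattice, to $\varpi^{-a}\xi$ at $\lambda$, to $u(\zeta)$ at $p$, and to $e$ at all other places. Put
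\[
y'=y-\pr(y),\qquad R=\bigl(1-q(y')\bigr)/q(u_0).
\]
Then $R$ is totally positive. From \eqref{eq:proj} and \eqref{eq:xi} we obtain:
\[
\begin{array}{lll}
y'\in e+(M/\nu)\cN_\fq, & R\in(M/\nu^2)O_\fq & \text{for }\fq\nmid p\lambda;\\[2pt]
y'\in u(\zeta)-\alpha u_0+(M/\nu)\cN_p,\quad & R\in\Nrd(\alpha)+(M/\nu^2)O_p\quad & \text{at }p;\\[2pt]
\varpi^ay'\in\xi+(M/\nu)\cN_\lambda, & R\in\varpi^{-2a-C}(M/\nu^2)O_\lambda & \text{at }\lambda .
\end{array}
\]
In the last line we used that the valuation of $M$ at $\lambda$ is at most $\delta a/2$.

The reduced norm maps $O_{D,\fq}$ onto $O_\fq$, and it maps $1+p^jO_{D,p}$ onto $1+p^jO_p$. Hence there are local elements of norm $R$ with
\[
\beta_\fq\in n_0O_{D,\fq}\ \ (\fq\nmid p\lambda),\qquad\beta_p\in(1+p^jO_{D,p})\alpha,\qquad\beta_\lambda\in\varpi^{1-a}\ell^{c_2j}O_{D,\lambda}.
\]
Let $\beta\in D$ be given by Lemma~\ref{lem:quat}, and put $u=y'+\beta u_0$. Then $q(u)=1$. The vector $u$ satisfies \eqref{eq:atlambda}, it lies in $u(\zeta)+p^j\cN_p$, and it lies in $e+n_0\cN_\fq$ for $\fq\nmid p\lambda$. In particular $u\in K_\fq e$ for all $\fq\neq\lambda$.

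\subsubsection{}
By Witt's theorem there is a $t\in I(F)$ with $t^{-1}e=u$. (The spinor norm can be corrected in $\SO(F^n)$, where it takes all totally positive values.) The stabilizer of $e$ in $I$ is $J$, so $t\in J(F_\fq)K_\fq$ for all $\fq\neq\lambda$. The group $J$ is simply connected and $J(F_\lambda)$ is not compact. By strong approximation we can multiply $t$ on the left by an element of $J(F)$ to get $t\in I^\circ$. By \ref{sss:lambda} we have $tg\in\Sigma(\Lambda^+)$, and the proposition is proved.\qed

\section{An upper bound for the dimension of the orbit closure}\label{sec:upper}

From now on $n$ is large enough for Proposition~\ref{prop:approx} to hold for all $i$. We keep the notation of \ref{ssec:sphnot} and \ref{ssec:chart}. Let $\cO$ be the ring of integers of the completed maximal unramified extension of $k_{v_i}$, with $|p|=1/p$. All the $y(g)$ are $\cO$-valued points of $X$. We write $\cO\langle\zeta\rangle$ for the ring of restricted power series in $\kappa$ variables.

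\begin{lemma}\label{lem:analytic}
For every $g\in\cG$ there is a morphism $\varphi_g\colon\mathrm{Spf}\,\cO\langle\zeta\rangle\to X$, constant modulo $p^2$, such that $\varphi_g(0)=y(g)$ and such that $\varphi_g(\zeta)=y(tg)$ whenever $\zeta\in\Z_p^\kappa$, $t\in I^\circ$ and $t^{-1}e=u(\zeta)$.
\end{lemma}

\begin{proof}
The $p$-divisible group of $y(g)$ is identified with $\cA[p^\infty]$, for all $g$. By rigidity of quasi-isogenies (\cite{Katz}, Section~1), if $K_p$ is small enough then its elements act as automorphisms of $\cA[p^\infty]$ over $\cO/p^2$. They therefore act on the value $\mathbb D$ of the Dieudonn\'e crystal on the nilpotent divided power thickening $\cO\to\cO/p^2$. This action comes from a $\Q_p$-algebraic representation. With $K_p$ and the $X_\nu$ small enough, $t(\zeta)^{-1}$ acts on $\mathbb D$ by a matrix over $\cO\langle\zeta\rangle$ that is congruent to $1$ modulo $p^2$. None of these choices depends on $g$.

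Let $\Fil\subset\mathbb D$ be the Hodge filtration. Then $t(\zeta)^{-1}\Fil$ is a Lagrangian lift of $\Fil\bmod p^2$ to $\cO\langle\zeta\rangle$. By the theorems of Grothendieck--Messing and Serre--Tate (\cite{Messing}, Chapter~V), it defines a principally polarized deformation of $y(g)\bmod p^2$. This is $\varphi_g$.

An element $t\in I^\circ$ gives a prime-to-$p$ quasi-isogeny of $\cA$ over $\cO/p^2$. It identifies $y(tg)$ with $y(g)$ modulo $p^2$, compatibly with polarizations and level structures. Under this identification, $y(tg)$ is the deformation with filtration $t^{-1}\Fil$. If $t^{-1}e=u(\zeta)$ then $t=j\,t(\zeta)$ with $j\in J(F\otimes\Q_p)$. The element $j$ preserves $\Fil$, because $J$ acts on $\cA$ in characteristic $0$. Hence $t^{-1}\Fil=t(\zeta)^{-1}\Fil$.
\end{proof}

\begin{lemma}\label{lem:schwarz}
Let $\Phi\in\cO\langle\zeta\rangle$, $\zeta_*\in p^2\Z_p^\kappa$ and $b\geq2$. If $\Phi$ has a zero in every residue class modulo $p^{b+s}$ in $\zeta_*+p^b\Z_p^\kappa$, then $|\Phi(0)|\leq p^{-p^s}$.
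\end{lemma}

\begin{proof}
Put $B=p^s$ and write $\Phi(\zeta_*+p^bx)=\sum c_\mu x^\mu$, so that $|c_\mu|\leq p^{-b|\mu|}$. Let $\Phi_0$ be the sum of the terms with $|\mu|<B$, and write $\Phi_0=\sum a_\mu\binom x\mu$. Then $\max|a_\mu|$ is the supremum of $|\Phi_0|$ on $\Z_p^\kappa$.

For $|\mu|<B$, the value of $\binom x\mu$ modulo $p$ depends only on $x$ modulo $p^s$. Each class modulo $p^s$ contains a point where $|\Phi_0|\leq p^{-bB}$. So $\max|a_\mu|\leq\max(p^{-bB},\,p^{-1}\max|a_\mu|)$, which gives $\max|a_\mu|\leq p^{-bB}$. Therefore $|c_\mu|\leq p^{-bB+B}$ for $|\mu|<B$.

Now evaluate at $x=-p^{-b}\zeta_*$, where $|x|\leq p^{b-2}$. The terms with $|\mu|<B$ have absolute value at most $p^{-B}$, and the others at most $p^{-2B}$.
\end{proof}

For a homogeneous polynomial $P\neq0$ over $O_k$ in the projective coordinates of $X$, let $h(P)$ be the logarithm of the largest absolute value of a conjugate of a coefficient.

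\begin{proposition}\label{prop:extrapolate}
Let $a$ be large, and suppose $\deg P+h(P)\leq Q^{\eta/2}$. If $P$ vanishes on $Y_a$ then it vanishes on $Y_{a+1}$.
\end{proposition}

\begin{proof}
Since $\Lambda_{a,0}=\Lambda_{a+1,r}$, it suffices to show, for each $i$, that if $P$ vanishes on $Y(\Lambda^+)$ then it vanishes on $Y(\Lambda)$. Let $y=y(g)$ with $g\in\Sigma(\Lambda)$ reduced, and suppose $P(y)\neq0$. For $\sigma\in\Gal(\kbar/k)$, let $\|P(\sigma y)\|\leq1$ be the absolute value of $P(\sigma y)$ at $v_i$, computed with projective coordinates whose largest absolute value is $1$.

Suppose $g^\sigma$ is round. Choose a coordinate $x_0$ that is a unit at $\sigma y=y(g^\sigma)$, and let $\Phi\in\cO\langle\zeta\rangle$ be the pull-back of $P/x_0^{\deg P}$ under $\varphi_{g^\sigma}$. By Proposition~\ref{prop:approx} and Lemma~\ref{lem:analytic}, Lemma~\ref{lem:schwarz} applies to $\Phi$. It gives $\|P(\sigma y)\|\leq p^{-Q^\eta}$. By Lemma~\ref{lem:round} we conclude that
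\[
\int_{\Gal(\kbar/k)}\log\|P(\sigma y)\|\,d\sigma\leq-\tfrac12Q^\eta\log p .
\]
On the other hand, by the product formula and the height bound in Lemma~\ref{lem:count}, the integral is at least $-C\bigl(a\deg P+h(P)\bigr)\geq-CaQ^{\eta/2}$. For large $a$ this is a contradiction.
\end{proof}

The Zariski closures in $X_{\kbar}$ of the sets $\bigcup_{a\geq a_0}Y_a$ decrease with $a_0$, so they are eventually constant. Let $\cY$ be this eventual value.

\begin{theorem}\label{thm:dim}
We have $\dim\cY\leq c_3n$, with $c_3$ independent of $n$.
\end{theorem}

\begin{proof}
Put $\Delta=\dim\cY$ and suppose $\Delta>4c_1n/\eta$. Choose $\Delta+1$ linear forms over $\Z$ such that no non-zero homogeneous polynomial in them vanishes on $\cY$. For large $a$, Lemma~\ref{lem:count} gives an integer $B\ll Q^{c_1n/\Delta}$ such that the number of monomials of degree $B$ in these forms is at least $2\,\#Y_a$.

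The polynomials of degree $B$ in these forms that vanish on $Y_a$ form a subspace defined over $k$, because $Y_a$ is Galois-stable. This subspace has dimension at least $\#Y_a$, and its height is $\ll\#Y_a\cdot aB$. By Siegel's lemma \cite{BV} it contains a polynomial $P\neq0$ over $O_k$ with $h(P)\ll aB$.

For large $a$ we then have $\deg P+h(P)\leq Q^{\eta/2}$, and this inequality persists when $a$ increases with $P$ fixed. By Proposition~\ref{prop:extrapolate}, $P$ vanishes on $Y_{a'}$ for all $a'\geq a$. Hence it vanishes on $\cY$, a contradiction.
\end{proof}

\section{Comparison with the Mumford--Tate group}\label{sec:end}

Let $\mathfrak H$ be the Siegel space of $W$, and let $x\in\mathfrak H$ be the point given by $\cA$. Let $\mathfrak g=\mathfrak{so}(\cV)$ be the Lie algebra of $\cG$, viewed as a $\Q_\ell$-subalgebra of $\mathfrak{sp}(W\otimes\Q_\ell)$. It is generated by its subspace $\Hom(E,F_\lambda^n)$.

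\begin{lemma}\label{lem:ratner}
There is a connected $\Q$-subgroup $\cP\subset\Sp(W)$ such that $\mathfrak g\subset\Lie\cP\otimes\Q_\ell$ and such that the image of $\cP(\R)^+x$ in $X(\C)$ is contained in $\cY(\C)$.
\end{lemma}

\begin{proof}
Let $\Gamma\subset\Sp(W)(\Q)$ be the stabilizer of $W_\Z[1/\ell]$ and of the level structure. There is a continuous map
\[
\Omega=\Gamma\backslash\bigl(\Sp(W\otimes\R)\times\Sp(W\otimes\Q_\ell)\bigr)\longrightarrow X(\C)
\]
that sends $(1,g)$ to $y(g)$ and $(g_\infty,1)$ to the image of $g_\infty x$.

We use Ratner's theorem in the following form. Let $N\in\mathfrak{sp}(W\otimes\Q_\ell)$ be nilpotent. The closure in $\Omega$ of $\{\exp(sN):s\in\Q_\ell\}$ is the orbit of the base point under a subgroup of finite index in $\cP_N(\R)\times\cP_N(\Q_\ell)$. Here $\cP_N$ is a connected $\Q$-subgroup with $N\in\Lie\cP_N\otimes\Q_\ell$ (\cite{Tomanov}, Theorem~1). Moreover, the unipotent orbit is equidistributed in its closure (\cite{Ratner}, Theorem~3). In particular the closure does not change if we discard a bounded set of parameters $s$.

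Choose an injective linear map $\phi\colon E\to F_\lambda^n$ with totally isotropic image and with $\phi^{-1}(O_\lambda^n)=\Lambda_{0,r}$. Let $N\in\mathfrak g$ be the corresponding element. It is nilpotent, and $\exp(-sN)w=w-s\phi(w)$ for $w\in E$. If $s$ has valuation $-a$ at $\lambda$, with $a$ large, then
\[
\exp(sN)\cL_0\cap E=\Lambda_*\cap s^{-1}\Lambda_{0,r}=\Lambda_{a,r}.
\]
So $y(\exp(sN))\in\cY$ for all large $s$. It follows that $\cP_N(\R)^+x$ maps into $\cY(\C)$.

The same applies to $j\phi$, for every $j\in J(F_\lambda)$ that preserves $O_\lambda^n$. There are only countably many $\Q$-subgroups, so one group $\cP$ occurs for a set of $j$ of positive measure. Such a set is Zariski dense in $\mathrm{Res}_{F_\lambda/\Q_\ell}J$. Hence $\Lie\cP\otimes\Q_\ell$ contains $j\phi$ for all $j\in J(F_\lambda)$. The group $J(F_\lambda)$ spans $\End_{F_\lambda}(F_\lambda^n)$ over $\Q_\ell$, and $\phi$ is injective. So these elements span $\Hom(E,F_\lambda^n)$, which generates $\mathfrak g$.
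\end{proof}

\begin{proposition}\label{prop:M}
There is a semisimple $\Q$-subalgebra $\mathfrak m\subset\mathfrak{sp}(W)$, normalized by $\MT$, such that $\mathfrak g\subset\mathfrak m\otimes\Q_\ell$ and such that every simple factor of $\mathfrak m\otimes\Ql$ has dimension at most $c_4n^2$.
\end{proposition}

\begin{proof}
We recall some facts about weakly special subvarieties of $\mathfrak H$; see \cite{Moonen}, Section~4. Such a subvariety $Z$ through $x$ has the form $\cM(\R)^+x$. Here $\cM$ is a semisimple $\Q$-group, with no $\Q$-factor that is compact over $\R$, and $\cM$ is normal in the generic Mumford--Tate group of $Z$. In particular $\cM$ is normalized by $\MT$. It is determined by $Z$, being the smallest $\Q$-group that contains the transvections of $Z$. Connected components of intersections of weakly special subvarieties are weakly special. The Ax--Lindemann theorem (\cite{PT}, Theorem~6.1) says that the maximal irreducible algebraic subvarieties of the preimage of $\cY(\C)$ in $\mathfrak H$ are weakly special.

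Let $\cP$ be as in Lemma~\ref{lem:ratner}. By analytic continuation, the preimage of $\cY(\C)$ contains the connected component of $\cP(\C)x\cap\mathfrak H$ through $x$. So it contains a weakly special subvariety that contains $\cP(\R)^+x$. Let $Z=\cM(\R)^+x$ be the smallest weakly special subvariety containing $\cP(\R)^+x$, and put $\mathfrak m=\Lie\cM$. By Theorem~\ref{thm:dim} we have $\dim Z\leq c_3n$. Every $\Q$-simple factor of $\cM$ has a non-compact real factor. If the hermitian domain of that factor has dimension $s\leq c_3n$, then the factor has dimension at most $s^2+2s$. This gives the bound on the simple factors.

By minimality, $Z$ is stable under $\cP(\Q)\cap\cP(\R)^+$, which is dense in $\cP(\R)^+$. Hence $\cP(\R)^+$ preserves $Z$, and $\cP$ normalizes $\cM$. So $\Lie\cP\subset\mathfrak m\oplus\mathfrak z$, where $\mathfrak z$ is the centralizer of $\mathfrak m$ in $\mathfrak{sp}(W)$. Let $\mathfrak p'$ be the projection of $\Lie\cP$ to $\mathfrak z$. The elements of $\exp(\mathfrak p'\otimes\R)$ preserve $Z$ and commute with $\cM(\R)^+$. They fix $x$, because $x$ is the only point of $Z$ fixed by its stabilizer in $\cM(\R)^+$. So $\mathfrak p'$ consists of endomorphisms of the Hodge structure $W$, and it commutes with $\MT$.

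The projection $\mathfrak g\to\mathfrak z\otimes\Q_\ell$ is a Galois-equivariant homomorphism of Lie algebras, and the Galois group acts trivially on its image. Since $E$ has no Galois coinvariants, the projection vanishes on $\Hom(E,F_\lambda^n)$. So it is zero, and $\mathfrak g\subset\mathfrak m\otimes\Q_\ell$.
\end{proof}

\begin{proposition}\label{prop:proj}
The projection of $H$ to any simple factor of $\MT^{\mathrm{ad}}\otimes\Ql$ is trivial or surjective.
\end{proposition}

\begin{proof}
Take $n$ so large that $\binom n4>c_4n^2$ and $n>4r$. We extend scalars to $\Ql$. The space $\overline W=S\otimes V'\otimes U$ is a $\MT$-stable direct summand of $W\otimes\Ql$, and $\overline\cV=\cV\otimes_{F_\lambda}\Ql$ acts on it. Let $\mathfrak n$ be the set of elements of $\mathfrak m\otimes\Ql$ that lie in $\End(\overline W)$. This Lie algebra is stable under $\MT$ and contains $\mathfrak{so}(\overline\cV)$. By Proposition~\ref{prop:M}, the irreducible $\mathfrak{so}(\overline\cV)$-submodules of $\mathfrak n$ have dimension at most $c_4n^2$.

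The algebra $\End(V')$ commutes with $\overline\cV$. If $\mu\in\End(V')$ is non-zero and $f_1,\ldots,f_j\in\overline\cV$ are orthonormal, then $\mu f_1\cdots f_j$ generates a copy of the irreducible module $\bigwedge^j\overline\cV$. Therefore
\begin{equation}\label{eq:nowedge}
\mu f_1\cdots f_j\notin\mathfrak n\qquad\text{for }\mu\neq0\text{ and }4\leq j\leq r+1 .
\end{equation}

Let $E_1\subset\End(S\otimes V')$ be the span of the $\MT$-conjugates of $\overline E$. Since $\overline E\otimes\gamma_0\gamma_1\subset\mathfrak{so}(\overline\cV)$, we have $E_1\otimes\gamma_0\gamma_1\subset\mathfrak n$. Clifford multiplication gives $\End(S)=\bigoplus\bigwedge^j\overline E$, summed over the odd $j\leq r$. The summands are pairwise non-isomorphic irreducible $H$-modules. As $E_1$ is stable under $H$,
\[
E_1=\bigoplus_{j\text{ odd}}\ \textstyle\bigwedge^j\overline E\otimes M_j\qquad\text{for subspaces }M_j\subset\End(V').
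\]
Let $\mu\in M_j$ and let $w_1,\ldots,w_j\in\overline E$ be orthonormal. Because $j$ is odd, $w_1\cdots w_j\otimes\mu\otimes\gamma_0\gamma_1$ is, up to sign, the product of $\mu$ and $j+1$ orthonormal vectors of $\overline\cV$. By \eqref{eq:nowedge}, $M_j=0$ for $j\geq3$.

Thus $E_1=\overline E\otimes M_1$, and $\mathfrak n$ contains $\mu f_1f_2$ for all $\mu\in M_1$ and all orthonormal $f_1,f_2$. For orthonormal $f_1,\ldots,f_4$ we have
\[
[\mu f_1f_2,\ \mu'f_3f_4]=[\mu,\mu']\,f_1f_2f_3f_4 .
\]
By \eqref{eq:nowedge} again, the elements of $M_1$ commute. The algebra generated by $E_1$ is therefore $\End(S)\otimes R$ with $R$ commutative. Its centre $R$ is stable under $\MT$.

Let $V_0\subset V\otimes\Ql$ be an irreducible $\MT$-submodule. It lies in $S\otimes V'$ or in $V''$. The space $E_1$ preserves $V_0$, since $\overline E$ commutes with $\End(A)$. Suppose $V_0\subset S\otimes V'$. The image of $R$ in $\End(V_0)$ is a commutative algebra that is stable under $\MT$. Its nilradical is zero, because $V_0$ is irreducible. So the connected group $\MT$ acts trivially on it, and by Schur's lemma it consists of scalars. Hence $E_1$ and $\overline E$ have the same image in $\End(V_0)$.

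In both cases, then, the image of $\Lie H=[\overline E,\overline E]$ in $\End(V_0)$ is stable under $\MT$. Every simple factor of $\MT$ acts non-trivially on some $V_0$. So the image of $\Lie H$ in that factor is an ideal.
\end{proof}

\subsection{Proof of Theorem A.}
Let $G'$ be the product of the $\Q$-simple factors of $\MT^{\mathrm{ad}}$ that are of type B. By Proposition~\ref{prop:proj}, the image of $H$ in $\MT^{\mathrm{ad}}$ lies in $G'\otimes\Ql$.

By Deligne's construction (\cite{DelShim}, Proposition~2.3.10; see also \cite{Vasiu}, Section~5) there is an abelian variety $A'$, over a finite extension of $k$, whose adjoint Mumford--Tate group is $G'$, with the same Hodge structure on $\Lie G'$. By \cite{DelHodge}, the Galois actions on $\Lie G'\otimes\Q_\ell$ given by $A$ and by $A'$ agree over a finite extension. The Mumford--Tate conjecture holds for every abelian variety whose adjoint Mumford--Tate group has only factors of type B (\cite{Vasiu}, Theorem~1.3.4 and Example~1.3.5(iv)). Applying this to $A'$, we see that $G_\ell\to G'\otimes\Q_\ell$ is surjective. The image of $H$ is therefore normal in $G'\otimes\Ql$, and so $H$ is normal in $\MT\otimes\Ql$.\qed

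\subsection{Proof of Theorem B.}
By Theorem~A, the derived group of $G_\ell$ is normal in $\MT\otimes\Q_\ell$. The two groups have the same connected centre (\cite{Vasiu}, Theorem~1.3.1). A simple factor of $\MT$ that is not contained in $G_\ell$ would therefore commute with $G_\ell$. By Faltings's theorem it would commute with $\MT$, which is absurd. So $G_\ell=\MT\otimes\Q_\ell$. The equality for all other primes follows from \cite{LP}, Theorem~4.3. The assertions about $\Image(\rho_\ell)$ follow from \cite{CMadelic}, Theorem~A.\qed

\subsection{Proof of Corollary C.}
By \ref{ssec:red} we may assume that $k$ is a number field. The representation $V\otimes\Ql$ is irreducible and symplectic. It is a tensor product of minuscule representations of the classical simple factors of $G_\ell$, and the connected centre of $G_\ell$ is the group of homotheties.

A minuscule representation of a classical simple group of rank $s$ has dimension at most $2^s$, with equality only for the spin representation of $\mathrm B_s$. So in case (i) all factors are of type B, and Theorem~B applies.

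For (ii) we use \cite{Pink}, Theorem~5.13. For $\ell$ in a set of density one, the derived group of $G_\ell$ and its representation come from a $\Q$-simple group. The tensor factors are then conjugate, so each of them is symplectic and their number $j$ is odd. Suppose the conjecture fails. Then the factors are not of type B, and $G_\ell$ is not the full group of symplectic similitudes. The list of symplectic minuscule representations leaves the following possibilities for $2\dim A$:
\[
\begin{array}{ll}
\binom{2s}{s}^j & \text{(type $\mathrm A_{2s-1}$, with $s\geq3$ odd);}\\[2pt]
(2s)^j & \text{(type $\mathrm C_s$, with $s\geq3$ and $j\geq3$);}\\[2pt]
2^{(s-1)j} & \text{(type $\mathrm D_s$, with $s\geq6$ and $s\equiv2\bmod4$).}
\end{array}
\]
The first number is never a power of $2$. If the second is a power of $2$, its exponent is the product of an odd number $j\geq3$ and a number that is at least $3$. In the third, the exponent is odd and has a divisor $s-1\geq5$ with $s-1\equiv1\bmod4$. The exponents in (ii) have neither property.\qed

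\begin{remark}\label{rem:limits}
We used two features of type B. First, the spin representation of $\Spin(\cV)$ restricts to a multiple of $S$, so that $\cG$ acts on an abelian variety built from $A$ alone. Second, a maximal torus fixes a vector of $E$, which supplies the groups $I_i$. Half-spin representations of type D have the first feature but not the second. We know no substitute for the construction in types $\mathrm A_m$ ($m\geq2$) and $\mathrm C_m$ ($m\geq3$). For $\End(A_{\kbar})=\Z$, the three families displayed above are the cases that remain open.
\end{remark}

\end{document}
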